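\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[The endpoint of the spherical ergodic theorem]{Noncommutative ergodic averages of spheres over Euclidean spaces: the exact endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we find the necessary and sufficient condition on the singular numbers of an operator under which the spherical ergodic theorem holds for all trace-preserving actions of $\R^n$, $n\geq2$. For bilateral almost uniform convergence, the answer is the Lorentz space $L_{n/(n-1),1}$ when $n\geq3$, and a strictly smaller space than $L_{2,1}$, the small Lebesgue space of exponent $2$, when $n=2$. The underlying maximal inequality is optimal, up to a constant, for every prescribed distribution. For one-sided almost uniform convergence and $n\geq3$, the answer is $L_2$.
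\end{abstract}

\maketitle

\section{Introduction}

Let $\sigma_r$ be the uniform probability measure on the sphere of radius $r$ in $\R^n$, $n\geq2$. Given a measure-preserving action of $\R^n$, the $\sigma_r$-averages of an $L_p$ function converge almost everywhere as $r\to\infty$ when $n/(n-1)<p<\infty$. This is due to Jones \cite{Jon93} for $n\geq3$ and to Lacey \cite{Lac95} for $n=2$, and it rests on the maximal theorems of Stein \cite{Ste76} and Bourgain \cite{Bou86}. At the critical exponent, Bourgain \cite{Bou85} proved a restricted weak type inequality for $n\geq3$. In the plane that inequality holds for radial functions \cite{Lec87}, but Seeger, Tao and Wright \cite{STW03} disproved it in general by means of a Besicovitch set. See \cite[Section 3]{RoSe} for a recent account.

\bigskip

On von Neumann algebras, almost everywhere convergence is replaced by almost uniform (a.u.) or bilateral almost uniform (b.a.u.) convergence; see \cite{Lan76,Yea77,JuXu07}. Hong \cite{Hon20} proved b.a.u.\ convergence of spherical averages, as $r\to\infty$ and as $r\to0$, for $n\geq3$ and $n/(n-1)<p<\infty$. Hong, Lai and Wang \cite{HLW} then obtained the circular maximal theorem for $p>2$. Lai and Liu \cite{LaLi} proved operator-valued local smoothing in the sharp Sobolev range, with applications to circular means of general actions. For the averages $\sigma_r$, all these results require $p>n/(n-1)$. In the negative direction, Hong and Ricard \cite{HoRi} showed that the ergodic averages of an automorphism need not converge a.u.\ in $L_p$ when $p<2$.

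\bigskip

Our purpose is to find the exact range of the spherical ergodic theorem. For a nonincreasing function $\phi\geq0$ put
\begin{equation}\label{In}
I_n(\phi)=\int_0^1\phi(s)\,\frac{ds}{s^{1/n}}\quad(n\geq3),\qquad
I_2(\phi)=\int_0^1\Big(\int_0^s\phi^2\Big)^{\frac12}\frac{ds}{s\sqrt{\log(e/s)}}.
\end{equation}
Suppose that $\phi$ is integrable near $0$ and vanishes at infinity. We prove that \emph{b.a.u.\ convergence holds for all actions and all operators with singular numbers at most $\phi$ if and only if $I_n(\phi)<\infty$} (Theorem \ref{thm:bau}). The same functional gives the best possible bound for the maximal function (Theorem \ref{thm:max} and Remark \ref{rem:sharp}). For $n\geq3$, the corresponding condition for a.u.\ convergence is $\int_0^1\phi^2<\infty$ (Theorem \ref{thm:au}). We do not determine the condition for a.u.\ convergence in the plane.

The functional $I_2$ defines Fiorenza's small Lebesgue space \cite{Fio00}. It is finite on $L_2\log L(\log\log L)^{1+\varepsilon}$, and $I_2(\one_{(0,s)})\simeq\sqrt{s\log(e/s)}$ for $s\leq1$. As far as we know, the planar result is new even for commutative algebras.

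\bigskip

For $n\geq3$ we adapt the frequency splitting of \cite{Bou85}. In the plane, each dyadic frequency piece of the maximal operator has $L_2$ norm $O(1)$, and the main point is that $L$ pieces together have weak type $(2,2)$ constant $O(\sqrt L)$. This follows from orthogonality if the radii stay in $[1,2]$. For all radii we need different scales to be almost orthogonal at a fixed frequency, with no logarithmic loss. We obtain this from a wave packet estimate, Proposition \ref{pro:packets}. Its proof uses the cone square function estimate of Guth, Wang and Zhang \cite{GWZ20}, but only on groups of sectors whose number is controlled by the height of a level set, so that the $\varepsilon$-loss does no harm.

\bigskip

Section 2 fixes the framework. The maximal inequality is proved in Section 3, except for the planar estimate, which occupies Section 4. The individual ergodic theorems and their converses are in Section 5. The Appendix proves the operator-valued square function estimate.

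\section{Preliminaries and framework}

\subsection{Singular numbers}
Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and let $\mu(x)=(\mu_s(x))_{s>0}$ be the singular numbers of a measurable operator \cite{FaKo86}. Constants in $\lesssim$ depend only on $n$ and on fixed cutoff functions. We write $\langle t\rangle=1+|t|$.

A \emph{profile} is a nonincreasing right-continuous function $\phi:(0,\infty)\to[0,\infty)$ with $\int_0^1\phi<\infty$ and $\phi(\infty)=0$. The operators $x$ for which $\mu(x)$ is a profile form the closure of $L_1(\M)\cap\M$ in $L_1(\M)+\M$. They include all of $L_p(\M)$, $1\leq p<\infty$. From \eqref{In},
\begin{equation}\label{Iprop}
\int_0^1\phi\lesssim I_n(\phi)\lesssim\|\phi\|_{L_4(0,1)},\qquad I_n(\phi(\cdot/a))\leq aI_n(\phi)\quad(a\geq1).
\end{equation}
We often use the operator Cauchy--Schwarz inequality, in which $k$ is scalar:
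\begin{equation}\label{CS}
\Big|\int k(v)y(v)\,dv\Big|^2\leq\|k\|_1\int|k(v)|\,|y(v)|^2dv.
\end{equation}

\subsection{Noncommutative maximal functions}
As in \cite{CaRi,HoRi}, for a family $y=(y_r)$ we put
$$\mu^b_t(y)=\inf_{\tau(e^\perp)\leq t}\sup_r\|ey_re\|_\infty,\qquad
\mu^c_t(y)=\inf_{\tau(e^\perp)\leq t}\sup_r\|y_re\|_\infty,$$
where $e$ runs over projections. Then $\mu^b_t\leq\mu^c_t$ and $\mu^b_{t+s}(y+y')\leq\mu^b_t(y)+\mu^b_s(y')$, and likewise for $\mu^c$. Let
$$\|y\|_{L_2(\ell_\infty^c)}=\inf\{\|a\|_1^{1/2}:\ |y_r|^2\leq a\text{ for all }r\}.$$
This norm is countably subadditive by \eqref{CS}, and Chebyshev's inequality gives $\mu_t^c(y)\leq t^{-1/2}\|y\|_{L_2(\ell^c_\infty)}$.

A \emph{test family} is a finite family $(g_i,r_i)$ of mutually orthogonal projections of finite trace and of radii $r_i>0$. Its \emph{weight} is $w=\sum_i\tau(g_i)$. The next lemma uses Cuculescu's construction \cite{Cuc71}.

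\begin{lemma}\label{lem:test}
Let $r\mapsto y_r=y_r^*\in L_2(\M)$ be right-continuous. If $|\sum_i\tau(g_iy_{r_i})|\leq A\max(t,w)$ for every test family, then $\mu^b_{2t}(y)\leq A$.
\end{lemma}

\begin{proof}
Let $\lambda>A$ and let $(r_i)$ enumerate the positive rationals. Put $e_0=1$, $g_i=\one_{(\lambda,\infty)}(e_{i-1}y_{r_i}e_{i-1})$ and $e_i=e_{i-1}-g_i$. Then $e_iy_{r_i}e_i\leq\lambda$ and $\lambda\tau(g_i)\leq\tau(g_iy_{r_i})$. Each initial segment thus has $\lambda w\leq A\max(t,w)$, which forces $w\leq t$. So $e=\bigwedge e_i$ satisfies $\tau(e^\perp)\leq t$. Do the same for $-y$, intersect the two projections, and use right-continuity.
\end{proof}

\subsection{Noncommutative pointwise convergence}
We say that $y_r\to0$ b.a.u.\ (resp.\ a.u.) if for each $\varepsilon>0$ there is a projection $e$ with $\tau(e^\perp)<\varepsilon$ and $\|ey_re\|_\infty\to0$ (resp.\ $\|y_re\|_\infty\to0$). The side on which $e$ is placed does not affect our statements, since $\mu(x^*)=\mu(x)$. By intersecting countably many projections, $y_r\to0$ b.a.u.\ as $r\to\infty$ provided that
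\begin{equation}\label{crit}
\lim_{\rho\to\infty}\mu^b_t\big((y_r)_{r\geq\rho}\big)=0\quad\text{for every }t>0.
\end{equation}
The analogous criteria hold for $r\to0$ and for a.u.\ convergence.

\subsection{Group actions and multipliers}
A $W^*$-dynamical system $(\M,\tau,\R^n,\alpha)$ is a weak$^*$ continuous action of $\R^n$ by trace-preserving automorphisms. Put $\alpha(\nu)=\int\alpha(v)\,d\nu(v)$ and $S_r=\alpha(\sigma_r)$, and let $B_r$ be the average over the ball of radius $r$. We use the weak type inequality of \cite[Theorem 4.2]{Hon20}:
\begin{equation}\label{wiener}
\mu_t^b\big((B_rx)_{r>0}\big)\lesssim t^{-1}\|x\|_1.
\end{equation}

On $L_2(\M)$ write $\alpha(v)=e^{iv\cdot D}$. If $m(\xi)=\int k(v)e^{iv\cdot\xi}dv$, we call $k$ the kernel of $m(D)=\alpha(k)$. This operator has norm at most $\|k\|_1$ on every $L_p(\M)$. Let $F$ be the orthogonal projection onto the fixed points. Since $B_r\to F$ strongly on $L_2(\M)$,
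\begin{equation}\label{F}
\int_0^t\mu_s(Fx)\,ds\leq\int_0^t\mu_s(x)\,ds.
\end{equation}
Hence $F$ extends, with the same bound, to all $x$ for which $\mu(x)$ is a profile.

The spectrum $\operatorname{sp}x$ is the set of frequencies of $v\mapsto\alpha(v)x$, that is, the support of its Fourier transform. For compact spectra, $\operatorname{sp}x^*=-\operatorname{sp}x$ and $\operatorname{sp}(xy)\subset\operatorname{sp}x+\operatorname{sp}y$. If $x\in L_1(\M)$ and $0\notin\operatorname{sp}x$, then $\tau(x)=0$.

\section{Noncommutative endpoint maximal inequality}

This section is devoted to the following estimate.

\begin{theorem}\label{thm:max}
Let $n\geq2$. For every $W^*$-dynamical system, every $x\in L_1(\M)+\M$ and every $t>0$,
\begin{equation}\label{max}
\mu^b_t\big((S_rx)_{r>0}\big)\leq C_n\,I_n\big(s\mapsto\mu_{ts}(x)\big).
\end{equation}
If $n\geq3$, then also
\begin{equation}\label{maxc}
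\mu^c_t\big((S_rx)_{r>0}\big)\leq C_n\Big(\int_0^1\mu_{ts}(x)^2ds\Big)^{1/2}.
\end{equation}
\end{theorem}

Fix a smooth radial function $0\leq\eta\leq1$, equal to $1$ for $|\xi|\leq1$ and to $0$ for $|\xi|\geq2$. Let $\psi=\eta-\eta(2\,\cdot)$ and $P_l=\psi(2^{-l}D)$. For $2^k\leq r<2^{k+1}$ define
$$S_r^{\leq J}=S_r\,\eta(2^{k-J}D)\quad(J\geq0),\qquad S^j_r=S_rP_{j-k}\quad(j\geq1).$$
These operators have real even kernels, and $S_r=S_r^{\leq J}+\sum_{j>J}S_r^j$ strongly on $L_2(\M)$.

A ball of radius $\varepsilon r$ has $\sigma_r$-measure $O(\varepsilon^{n-1})$. This gives the standard bound $C2^Jr^{-n}(1+|v|/r)^{-n-1}$ for the kernel of $S_r^{\leq J}$. With $\Phi_r=\sum_{k\geq0}2^{-k}B_{2^kr}$ we therefore have
\begin{equation}\label{low}
\pm S_r^{\leq J}x\leq C2^J\Phi_rx\quad(x\geq0),\qquad |S_r^{\leq0}x|^2\leq C\Phi_r(|x|^2)\quad(x\in L_2(\M)).
\end{equation}
Note that \eqref{wiener} also holds for $\Phi_r$.

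\begin{lemma}\label{lem:L2}
For $j\geq1$ we have $\|(S_r^jx)_{r>0}\|_{L_2(\ell^c_\infty)}\lesssim2^{-j(n-2)/2}\|x\|_2$.
\end{lemma}

\begin{proof}
On $[2^k,2^{k+1}]$ let $y(r)=S_rP_{j-k}x$. Compare $y(r)$ with its mean over a subinterval of length $\ell=2^{k-j}$ containing $r$. By \eqref{CS},
$$|y(r)|^2\leq a_k:=2\int_{2^k}^{2^{k+1}}\big(\ell^{-1}|y(s)|^2+\ell|y'(s)|^2\big)ds.$$
Since $|\hat\sigma_1(\xi)|+|\nabla\hat\sigma_1(\xi)|\lesssim|\xi|^{-(n-1)/2}$, the spectral theorem gives $\|a_k\|_1\lesssim2^{-j(n-2)}\|P_{j-k}x\|_2^2$. Take $a=\sum_ka_k$.
\end{proof}

When $n=2$ this lemma gives no decay, and we use the following instead.

\begin{proposition}\label{pro:plane}
Let $n=2$ and $x\in L_2(\M)\cap\M$. For every test family of weight $w$ and all $L,j\geq1$,
\begin{align}
\Big|\sum_i\tau\Big(g_i\sum_{j'=1}^LS^{j'}_{r_i}x\Big)\Big|&\lesssim (Lw)^{1/2}\|x\|_2,\label{plane1}\\
\Big|\sum_i\tau(g_iS^j_{r_i}x)\Big|&\lesssim2^{-j/18}w^{5/9}\|x\|_\infty^{1/9}\|x\|_2^{8/9}.\label{plane2}
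\end{align}
\end{proposition}

We assume it for now and prove it in Section 4.

\begin{proof}[Proof of Theorem \ref{thm:max}]
Every $x$ is a combination of four positive operators with singular numbers at most $\mu_{s/2}(x)$, and we may multiply $\tau$ by any constant. By \eqref{Iprop}, it is thus enough for \eqref{max} to show $\mu_3^b((S_rx)_r)\lesssim I_n(\phi)$ when $x\geq0$, $\phi=\mu(x)$ and $I_n(\phi)<\infty$.

Given $t_k\downarrow0$, let $\lambda_k=\phi(t_k)$ and write
$$x=\min(x,\lambda_0)+x',\qquad x'=\sum_{k\geq0}x_k,\qquad x_k=\min(x,\lambda_{k+1})-\min(x,\lambda_k).$$
Then $0\leq x_k\leq\lambda_{k+1}$ and $\mu(x_k)\leq\phi\one_{(0,t_k)}$. We will have $t_0\geq1/2$, so the first term is bounded by $\lambda_0\lesssim I_n(\phi)$. Only $x'$ remains.

\emph{The case $n\geq3$.} Take $t_k=2^{-nk}$. Both $2^k\|x_k\|_1$ and $2^{-k(n-2)/2}\|x_k\|_2$ are at most $2^{-k(n-1)}\lambda_{k+1}$, and the sum of these numbers is $\lesssim I_n(\phi)$. Split
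$$S_rx'=\sum_kS_r^{\leq k}x_k+\sum_k\sum_{j>k}S_r^jx_k.$$
By \eqref{low}, the first sum lies between $\pm C\Phi_r(\sum_k2^kx_k)$, so \eqref{wiener} applies to it. By Lemma \ref{lem:L2}, the second has $L_2(\ell_\infty^c)$ norm $\lesssim I_n(\phi)$. Hence each has $\mu_1^b\lesssim I_n(\phi)$.

\emph{The case $n=2$.} Take $t_k=2^{-2^k}$ and $A_k=(\int_0^{t_k}\phi^2)^{1/2}$. Integrating over the disjoint intervals $(t_k,t_k^{1/2})$ in \eqref{In} gives $\sum_k2^{k/2}A_k\lesssim I_2(\phi)$. Moreover
$$\|x_k\|_2\leq A_k,\qquad\|x_k\|_\infty\leq t_{k+1}^{-1/2}A_k=2^{2^k}A_k,\qquad\|x'\|_1\leq A_0.$$
By \eqref{low} and \eqref{wiener}, $\mu^b_1((S_r^{\leq0}x')_r)\lesssim A_0$. Let $y_r=(S_r-S_r^{\leq0})x'$. Apply \eqref{plane1} to $x_k$ with $L=2^{k+1}$, and \eqref{plane2} for $j>L$. Since $2^{-L/18}2^{2^k/9}=1$,
$$\Big|\sum_i\tau(g_iy_{r_i})\Big|\lesssim\sum_k\big(2^{k/2}w^{1/2}+w^{5/9}\big)A_k\lesssim I_2(\phi)\max(1,w).$$
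Lemma \ref{lem:test} gives $\mu_2^b(y)\lesssim I_2(\phi)$, and \eqref{max} follows.

Finally let $n\geq3$. For $x\in L_2(\M)$, the second part of \eqref{low}, \eqref{wiener} and Lemma \ref{lem:L2} give $\mu_t^c((S_rx)_r)\lesssim t^{-1/2}\|x\|_2$. For general $x$, apply this to $x\one_{(\mu_t(x),\infty)}(|x|)$. The remainder has norm at most $\mu_t(x)$, which proves \eqref{maxc}.
\end{proof}

\section{Noncommutative circular means}

In this section $n=2$, and we prove Proposition \ref{pro:plane}. Write $\omega(\theta)=(\cos\theta,\sin\theta)$. Given $R\geq1$, let
$$N=\lceil2\pi R^{1/2}\rceil,\qquad\delta=2\pi/N,\qquad\omega_\nu=\omega(\nu\delta)\quad(\nu\in\mathbb Z/N\mathbb Z).$$
Thus $1/(4R)\leq\delta^2\leq1/R$. We denote the cyclic distance by $|\nu-\nu'|$. Choose the usual smooth sector cutoffs $\psi_\nu\geq0$, supported in
$$\{h\omega(\theta):1/4\leq h\leq4,\ |\theta-\nu\delta|\leq\delta\},$$
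with $\sum\psi_\nu^2\leq1$ and with equality for $1/2\leq|\xi|\leq2$. Let $k_{\nu,t}$ be the kernel of $T_\nu(t)=e^{it|D|}\psi_\nu(D)$. On the sector, the derivatives of $|\xi|-\xi\cdot\omega_\nu$ along $\omega_\nu$ and $\delta\omega_\nu^\perp$ are $O(\delta^2)$. Integration by parts then gives
\begin{equation}\label{kernel}
\begin{gathered}
|k_{\nu,t}(v)|\lesssim\langle t/R\rangle^{10}\,W_\nu(v-t\omega_\nu),\\
W_\nu(v)=\delta\big(1+|v\cdot\omega_\nu|+\delta|v\cdot\omega_\nu^\perp|\big)^{-10}.
\end{gathered}
\end{equation}

Let $g(t)$ be a finite linear combination of projections of finite trace, whose coefficients are real bounded measurable functions supported in $[-3R,3R]$. We call $g$ \emph{admissible of mass $w$} if
$$\|g(t)\|_\infty\leq1,\qquad\int g(t)^2dt\leq1,\qquad\int\|g(t)\|_1dt\leq w.$$
The middle condition is an operator inequality. It replaces the classical fact that a linearized maximal function uses one radius at each point.

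\begin{proposition}\label{pro:packets}
Let $g$ be admissible of mass $w$ and $Z_\nu=R^{-1}\int T_\nu(t)g(t)\,dt$. Then
$$\sum_\nu\|Z_\nu\|_{9/5}^{9/5}\lesssim w/R.$$
\end{proposition}

With exponent $2$ this follows from the spectral theorem. What we need is an exponent below $2$ with no loss in $R$. We first show how it is used.

\begin{proof}[Proof of Proposition \ref{pro:plane}]
Consider first a test family with all $r_i\geq2$. For dyadic $R\geq2$ put
$$z_R=\sum_{R\leq r_i<2R}S_{r_i}P_0g_i,\qquad w_R=\sum_{R\leq r_i<2R}\tau(g_i).$$
We have $\hat\sigma_r(\xi)=\int e^{it|\xi|}\rho_r(t)dt$, where $\rho_r(t)=\pi^{-1}(r^2-t^2)^{-1/2}\one_{|t|<r}$. The function $\lambda_r=\rho_r*(\one_{[0,1]}-\one_{[-1,0]})$ is supported in $|t|\leq r+1$. The bounds $\rho_r\leq r^{-1/2}(r-|t|)^{-1/2}$ and $|\rho_r'|\leq r^{-1/2}(r-|t|)^{-3/2}$ give
$$|\lambda_r(t)|\lesssim r^{-1/2}\langle|t|-r\rangle^{-3/2}.$$
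So for a small constant $c$, the function $g^R(t)=cR^{1/2}\sum_{R\leq r_i<2R}\lambda_{r_i}(t)g_i$ is admissible of mass $w_R$. With $b(\xi)=\psi(\xi)|\xi|/(2ic(1-\cos|\xi|))\in C_c^\infty$,
\begin{equation}\label{zR}
z_R=R^{-1/2}b(D)\int e^{it|D|}g^R(t)\,dt=R^{1/2}\sum_\nu\psi_\nu(D)b(D)Z_\nu.
\end{equation}
We use H\"older's inequality with exponents $9/5$ and $9/4$, Proposition \ref{pro:packets}, and $\sum\|\psi_\nu(D)x\|_2^2\leq\|x\|_2^2$. This yields
\begin{equation}\label{pair}
|\tau(x^*z_R)|\lesssim R^{-1/18}w_R^{5/9}\max_\nu\|\psi_\nu(D)x\|_\infty^{1/9}\,\|x\|_2^{8/9}.
\end{equation}
Let $R'\leq R$, and keep the sectors at scale $R$. The first formula in \eqref{zR} and \eqref{kernel} give $\|z_{R'}\|_2^2\lesssim w_{R'}$ and $\|\psi_\nu(D)z_{R'}\|_\infty\lesssim R'^{1/2}$. By \eqref{pair},
$$|\tau(z_{R'}^*z_R)|\lesssim(R'/R)^{1/18}w_R^{5/9}w_{R'}^{4/9}.$$
Summing over $R'\leq R$, we obtain
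\begin{equation}\label{orth}
\Big\|\sum_Rz_R\Big\|_2^2\lesssim\sum_Rw_R.
\end{equation}

Now take any test family. Let $w(k)$ be the weight of its part with $2^k\leq r_i<2^{k+1}$, and let $z_{k,l}$ be the sum of $S_{r_i}P_lg_i$ over that part. For the rescaled action $v\mapsto\alpha(2^{-l}v)$, the operator $z_{j-l,l}$ is of the form $z_R$ with $R=2^j$. Almost orthogonality in $l$ and \eqref{orth} give
$$\Big\|\sum_l\sum_{j=1}^Lz_{j-l,l}\Big\|_2^2\lesssim\sum_l\sum_{j=1}^Lw(j-l)=Lw.$$
Pairing with $x$ proves \eqref{plane1}. Finally let $\tilde P_l=P_{l-1}+P_l+P_{l+1}$. By \eqref{pair},
$$\Big|\sum_l\tau(x^*z_{j-l,l})\Big|\lesssim2^{-j/18}\|x\|_\infty^{1/9}\sum_lw(j-l)^{5/9}\|\tilde P_lx\|_2^{8/9},$$
and H\"older's inequality proves \eqref{plane2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:packets}]
Fix $0<\kappa\leq1$. Let $a_\nu$ be the partial isometry in the polar decomposition of $Z_\nu\one_{(\kappa,\infty)}(|Z_\nu|)$, and put
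$$p_\nu=a_\nu^*a_\nu+a_\nu a_\nu^*,\qquad X=R\sum_\nu\tau(p_\nu)<\infty.$$
We shall prove
\begin{equation}\label{level}
X\lesssim\kappa^{-7/4}w.
\end{equation}
Since $\|Z_\nu\|_\infty\lesssim1$ by \eqref{kernel} and $7/4<9/5$, integration in $\kappa$ then finishes the proof.

\medskip
\emph{Step 1: a local bound.} Fix $\nu$ and a dyadic $d\geq1$, and put
$$\Omega(v)=1+(\delta^2v\cdot\omega_\nu)^2+(d^{-1}\delta\,v\cdot\omega_\nu^\perp)^2.$$
Then $\int\Omega^{-2}=\pi d\delta^{-3}$ and $\Omega(v+v')\leq2\Omega(v)\Omega(v')$. For $|\nu'-\nu|\leq2d$ we also have
\begin{equation}\label{Omega}
\Omega(v)\leq\big(1+|v\cdot\omega_{\nu'}|+\delta|v\cdot\omega_{\nu'}^\perp|\big)^2,\qquad\Omega(t\omega_{\nu'})\lesssim\langle t/R\rangle^2.
\end{equation}
We claim that
\begin{equation}\label{sparse}
\Big\|\alpha(\Omega^{-2})\sum_{|\nu'-\nu|\leq2d}p_{\nu'}\Big\|_\infty\lesssim\kappa^{-2}d/\delta.
\end{equation}

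Let $|t|\leq3R$. For every bounded continuous Hilbert space valued function $G$,
\begin{equation}\label{weighted}
\sum_{|\nu'-\nu|\leq2d}\int\Big\|\int k_{\nu',t}(v)G(y+v)dv\Big\|^2\frac{dy}{\Omega(y)^2}\lesssim\int\|G(y)\|^2\frac{dy}{\Omega(y)^2}.
\end{equation}
Indeed, write $G=\Omega G_1$. The quotient $\Omega(y+v)/\Omega(y)$ is a sum of four products of a bounded function of $y$ and a polynomial $q(v)$ with $|q|\lesssim\Omega$. By \eqref{kernel} and \eqref{Omega}, the multipliers with kernels $qk_{\nu',t}$ are uniformly bounded. They are supported in the sectors, which have bounded overlap. Plancherel's theorem for $G_1$ gives \eqref{weighted}.

Represent $\M$ on a Hilbert space and apply \eqref{weighted} to $G(y)=\alpha(y)(g(t))\zeta$ for an arbitrary vector $\zeta$. We get
$$\alpha(\Omega^{-2})\sum_{|\nu'-\nu|\leq2d}|T_{\nu'}(t)g(t)|^2\leq C\alpha(\Omega^{-2})(g(t)^2).$$
By \eqref{CS}, $|Z_{\nu'}|^2\leq6R^{-1}\int|T_{\nu'}(t)g(t)|^2dt$. Since $\int g(t)^2dt\leq1$, it follows that
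$$\alpha(\Omega^{-2})\sum_{|\nu'-\nu|\leq2d}|Z_{\nu'}|^2\leq CR^{-1}d\delta^{-3}\leq C'd/\delta.$$
The same holds for $Z_{\nu'}^*$, using the conjugate kernels. As $p_{\nu'}\leq\kappa^{-2}(|Z_{\nu'}|^2+|Z_{\nu'}^*|^2)$, this proves \eqref{sparse}.

\medskip
\emph{Step 2: distant directions are almost disjoint.} We work in $\N=L_\infty(\R)\bar\otimes\M$, and $\langle\cdot,\cdot\rangle$ denotes the inner product of $L_2(\N)$. Fix a real Schwartz function $\chi$ with $\chi\geq1$ on $[-3,3]$ and Fourier support in $[-1/4,1/4]$. Put
$$u_\nu(t)=\chi(t/R)T_\nu(-t)a_\nu,\qquad m_\nu(t)=\langle t/R\rangle^{-4}\alpha(-t\omega_\nu)\alpha(W_\nu)p_\nu.$$
For $|z|=1$, expanding $|\bar za_\nu^*-a_\nu^*a_\nu|^2\geq0$ gives $2\re(za_\nu)\leq p_\nu$. Together with \eqref{kernel} and \eqref{CS}, this shows that
\begin{equation}\label{major}
\pm\re u_\nu\leq Cm_\nu,\qquad|u_\nu|^2+|u_\nu^*|^2\leq Cm_\nu.
\end{equation}
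By invariance of the trace, $\langle m_\nu,m_{\nu'}\rangle=\tau(p_\nu\,\alpha(H_{\nu\nu'})p_{\nu'})$, where
$$H_{\nu\nu'}(y)=\iint\langle t/R\rangle^{-8}W_\nu(v)W_{\nu'}(v')\,dv\,dt,\qquad v'=y+v-t(\omega_\nu-\omega_{\nu'}).$$
Clearly $\int H_{\nu\nu'}\lesssim R$. Suppose that $d\leq|\nu-\nu'|<2d$. By \eqref{Omega},
$$\Omega(y)^2H_{\nu\nu'}(y)\lesssim\int\Omega(v)^2W_\nu(v)\int\delta\,\langle v'\cdot\omega_{\nu'}\rangle^{-2}dt\,dv\lesssim\frac1{d^2\delta},$$
because $v'\cdot\omega_{\nu'}$ is affine in $t$ with slope $1-\omega_\nu\cdot\omega_{\nu'}\simeq d^2\delta^2$. Using either $p_{\nu'}\leq2$ or \eqref{sparse}, we find
$$\sum_{\nu':\,d\leq|\nu-\nu'|<2d}\langle m_\nu,m_{\nu'}\rangle\lesssim\min(d,\kappa^{-2}d^{-1})\,R\,\tau(p_\nu).$$
Also $\|m_\nu\|_2^2\lesssim R\tau(p_\nu)$. Let $M=\lceil\kappa^{-4}\rceil$. Summing over $\nu$ and $d$ gives
\begin{equation}\label{msums}
\sum_{\nu,\nu'}\langle m_\nu,m_{\nu'}\rangle\lesssim\kappa^{-1}X,\qquad\sum_{|\nu-\nu'|\geq M}\langle m_\nu,m_{\nu'}\rangle\lesssim\kappa^2X.
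\end{equation}
All terms in these sums are nonnegative.

\medskip
\emph{Step 3: a decomposition.} We claim that
\begin{equation}\label{h12}
\re\sum_\nu u_\nu=h_1+h_2,\qquad\|h_1\|_4^4\lesssim\kappa^{-5/4}X,\qquad\|h_2\|_2^2\lesssim\kappa^{1/2}X.
\end{equation}
Cut $\mathbb Z/N\mathbb Z$ into arcs $J$ having between $M$ and $2M$ elements, or take a single arc if $N<M$. Colour the arcs with three colours so that distinct neighbours have different colours. It suffices to treat one colour. Then distinct arcs are at distance at least $M$.

Let $u_J=\re\sum_{\nu\in J}u_\nu$ and $m_J=\sum_{\nu\in J}m_\nu$. By \eqref{major}, $u_J=m_J^{1/2}c_Jm_J^{1/2}$ with $\|c_J\|_\infty\lesssim1$. Consider the following matrices over $\N$, with the unnormalized matrix trace: the row $V=(m_J^{1/2})_J$, with polar decomposition $V=U|V|$, and the diagonal matrices $c=\operatorname{diag}(c_J)$ and $\Delta=\operatorname{diag}(m_J^{1/2})$. Then $\sum_Ju_J=VcV^*=h_1+h_2$, where
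$$h_1=U\Delta c\Delta U^*,\qquad h_2=U\big(|V|c|V|-\Delta c\Delta\big)U^*.$$

Let $\R^3$ act on $\N$ by $(\gamma(v,s)f)(t)=\alpha(v)f(t-s)$. The spectrum of $u_\nu$ lies in the set $\Gamma_\nu$ of Theorem \ref{thm:square}. That theorem with $\varepsilon=1/16$, \eqref{major} and \eqref{msums} give
$$\|h_1\|_4^4\leq\sum_J\|u_J\|_4^4\lesssim M^{1/16}\sum_J\|m_J\|_2^2\lesssim\kappa^{-5/4}X.$$

For $h_2$ we use the Powers--St\o rmer type inequality $\|a-b\|_4^2\leq\|a^2-b^2\|_2$ for positive $a,b\in L_4$. To see it, put $h=a-b$. Since $a+b\geq\pm h$,
$$\tau(h^4)\leq\tau(|h|^3(a+b))=\tau\big(h|h|(a^2-b^2)\big)\leq\|h\|_4^2\|a^2-b^2\|_2.$$
Hence, by \eqref{msums},
$$\big\||V|-\Delta\big\|_4^4\leq\|V^*V-\Delta^2\|_2^2=\sum_{J\neq J'}\langle m_J,m_{J'}\rangle\lesssim\kappa^2X.$$
Also $\|\Delta\|_4^4\leq\|V\|_4^4=\|\sum_Jm_J\|_2^2\lesssim\kappa^{-1}X$. H\"older's inequality gives $\|h_2\|_2\lesssim(\kappa^2X)^{1/4}(\kappa^{-1}X)^{1/4}$, and \eqref{h12} is proved.

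\medskip
\emph{Step 4: conclusion.} The function $\tilde g(t)=g(t)/\chi(t/R)$, extended by zero outside $[-3R,3R]$, is self-adjoint and satisfies $\|\tilde g\|_s\leq w^{1/s}$ for $s\geq1$. Since $\tau(a_\nu^*Z_\nu)\geq\kappa\tau(p_\nu)/2$,
\begin{align*}
\frac{\kappa X}2&\leq R\sum_\nu\tau(a_\nu^*Z_\nu)=\Big\langle\re\sum_\nu u_\nu,\tilde g\Big\rangle\\
&\lesssim w^{3/4}(\kappa^{-5/4}X)^{1/4}+w^{1/2}(\kappa^{1/2}X)^{1/2}.
\end{align*}
Thus $X\lesssim\kappa^{-7/4}w$ or $X\lesssim\kappa^{-3/2}w$. In both cases \eqref{level} holds.
\end{proof}

\section{Noncommutative Jones--Lacey ergodic theorem at the endpoint}

We can now state and prove our main results.

\begin{theorem}\label{thm:bau}
Let $n\geq2$ and let $\phi$ be a profile.

{\rm(i)} Suppose $I_n(\phi)<\infty$. For every $W^*$-dynamical system and every $x$ with $\mu(x)\leq\phi$, we have $S_rx\to Fx$ b.a.u.\ as $r\to\infty$, and $S_rx\to x$ b.a.u.\ as $r\to0$.

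{\rm(ii)} Suppose $I_n(\phi)=\infty$. There are an ergodic action of $\R^n$ on a probability space and a function $x\geq0$ with $\mu(x)\leq\phi$ such that $S_rx$ is almost everywhere unbounded, both as $r\to\infty$ and as $r\to0$, along a fixed countable set of radii.
\end{theorem}

\begin{theorem}\label{thm:au}
Let $n\geq3$ and let $\phi$ be a profile. If $\int_0^1\phi^2<\infty$, both limits in Theorem \ref{thm:bau}{\rm(i)} hold a.u. If $\int_0^1\phi^2=\infty$, then for each of the two limits there are a system with $\tau(1)=1$ and an $x$ with $\mu(x)\leq\phi$ such that $S_rx$ does not converge a.u.
\end{theorem}

For Theorem \ref{thm:bau}(ii) we need a converse to \eqref{max}, whose proof comes after those of the two theorems.

\begin{proposition}\label{pro:lower}
There are $c,\rho>0$ depending only on $n\geq2$ with the following property. Let $\phi$ be a profile and $0<A<I_n(\phi)$. Then there are a bounded Borel function $f\geq0$ supported in $B(0,\rho)\subset\R^n$ with $\mu(f)\leq\phi$, and a set $G\subset B(0,\rho)$ with $|G|>1$, such that
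$$\sup_{r\in\mathbb Q\cap[1/2,\rho]}\sigma_r*f(z)>cA\qquad(z\in G).$$
\end{proposition}

\begin{remark}\label{rem:sharp}
Apply the proposition to $\phi(t\,\cdot)$ and multiply Lebesgue measure by $t$. With Theorem \ref{thm:max}, this gives, for every profile $\phi$ and $t>0$,
$$\sup\mu_t^b\big((S_rx)_{r>0}\big)\simeq I_n(\phi(t\,\cdot)),$$
where the supremum runs over all systems and all $x$ with $\mu(x)\leq\phi$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:bau}]
(i) Put $E_t(x)=\lim_{\rho\to\infty}\mu_t^b((S_rx-Fx)_{r\geq\rho})$. By \eqref{max}, \eqref{Iprop} and \eqref{F},
\begin{equation}\label{banach}
E_{t+s}(x+y)\leq E_t(x)+E_s(y),\qquad E_t(x)\leq C_tI_n(\mu(x)).
\end{equation}
By \eqref{crit} we must show that $E_t(x)=0$ for all $t>0$. As $N\to\infty$, the value of $I_n(\mu(\cdot))$ tends to $0$ on $x\one_{[0,1/N]}(|x|)$. By dominated convergence, it also tends to $0$ on $x\one_{(N,\infty)}(|x|)$. The rest of $x$ lies in $L_1(\M)\cap\M$, so by \eqref{banach} we may assume that $x$ does.

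Let $y_l=(\eta(2^{-l}D)-\eta(2^lD))x$. These operators are bounded in $\M$ and tend to $x-Fx$ in $L_2(\M)$, hence in $L_4(\M)$. Also $Fy_l=0$ and $E_t(Fx)=0$. By \eqref{Iprop} and \eqref{banach}, it remains to treat a fixed $y_l$. For $r\geq2^{J+l+1}$ we have $S_r^{\leq J}y_l=0$, so
$$E_t(y_l)\leq\mu^b_t\Big(\Big(\sum_{j>J}S_r^jy_l\Big)_{r>0}\Big).$$
This tends to $0$ as $J\to\infty$, by Lemma \ref{lem:L2} if $n\geq3$, and by \eqref{plane2} and Lemma \ref{lem:test} if $n=2$.

For $r\to0$, replace $Fx$ by $x$ and use $y_l=\eta(2^{-l}D)x$. Then $y_l\to x$ in $L_4(\M)$. Moreover $\|S_ry_l-y_l\|_\infty\to0$, since the kernel of $\eta(2^{-l}D)$ is integrable.

\medskip
(ii) By \eqref{Iprop}, $I_n(\phi(2^N\cdot))=\infty$ for all $N\geq1$. Proposition \ref{pro:lower} gives $f_N$ with $|\{f_N>\lambda\}|\leq2^{-N}|\{\phi>\lambda\}|$ whose maximal function exceeds $N$ on a set $G_N$ of measure greater than $1$. Regard $f_N$ and $G_N$ as living on the torus $Y=\R^n/(10\rho\mathbb Z)^n$, with its Haar probability measure.

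Choose rationally independent $\theta_N>0$ with $\theta_{2N}\to0$ and $\theta_{2N+1}\to\infty$. Let $\R^n$ act on $Y^{\mathbb N}$ by $v\cdot z=(z_N+\theta_Nv)_N$. No nontrivial character is invariant, so the action is ergodic. The function $x(z)=\sup_Nf_N(z_N)$ satisfies $\mu(x)\leq\phi$ and
$$S_{r/\theta_N}x(z)\geq\sigma_r*f_N(z_N).$$
The events $\{z_N\in G_N\}$ are independent, with probabilities bounded below. Almost surely they occur for infinitely many even and infinitely many odd $N$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:au}]
For the first assertion, repeat the proof of Theorem \ref{thm:bau}(i) with $\mu^c$ and \eqref{maxc} in place of $\mu^b$ and \eqref{max}.

Now let $\int_0^1\phi^2=\infty$. As in \cite{HoRi}, the example exploits the difference between rows and columns, and imitates a martingale by lacunary averages. For $l\geq1$ put
$$t_l=\min\big(4^{-l},\,|\{s<1:2^{l+1}\leq\phi(s)<2^{l+2}\}|\big).$$
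Then $\sum4^lt_l=\infty$ and $\sum2^lt_l\leq1$. Lay arcs end to end around $\R/\mathbb Z$, using $4^l$ arcs of length $t_l$ for each $l$ with $t_l>0$ in turn. Let $q_1,q_2,\dots$ be their indicator functions, and let $K_l$ be the set of indices in the $l$-th group. The arcs in one group are disjoint, and the whole sequence winds around the circle infinitely often.

Embed $L_\infty(\R/\mathbb Z)$ in the hyperfinite II$_1$ factor $\mathcal R$, preserving the trace. For $k\in K_l$ choose $a_k\in\mathcal R$ with $a_k^*a_k=q_k$ and $a_ka_k^*=p_l$, where $p_l$ is a fixed projection of trace $t_l$. Let $\M=L_\infty(\mathbb T^{\mathbb N})\bar\otimes\mathcal R$, with coordinate functions $z_k$. For scalars $c_k$, the operator $y=\sum_{k\in K_l}c_kz_ka_k$ satisfies $yy^*=\sum_{k\in K_l}|c_k|^2p_l$. Hence for bounded $(c_k)$ the following series converges in $L_1(\M)$, and
\begin{equation}\label{mult}
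\Big\|\sum_kc_kz_ka_k\Big\|_1\leq\sup_k|c_k|.
\end{equation}
Let $x=\sum_kz_ka_k$. Its $l$-th group has norm $2^l$ and support of trace $t_l$. If $\sum_{l>L}t_l\leq s<\sum_{l\geq L}t_l$, then $\mu_s(x)\leq2^{L+1}\leq\phi(s)$. Also $\mu_s(x)=0$ for $s\geq\sum t_l$. Thus $\mu(x)\leq\phi$.

Let $\alpha$ fix $\mathcal R$, and let $\alpha(v)z_k=e^{i\theta_kv_1}z_k$. Then $S_rx=\sum_km(r\theta_k)z_ka_k$, where $m(s)=\hat\sigma_1(s,0,\dots,0)$ is continuous, $m(0)=1$ and $m(\infty)=0$. Choose $\theta_1,r_1,\theta_2,r_2,\dots$ in turn, with $r_k\to\infty$, so that
$$|m(r_k\theta_j)|\leq4^{-k}\quad(j\leq k),\qquad|m(r_k\theta_j)-1|\leq4^{-k}\quad(j>k).$$
By \eqref{mult}, $S_{r_{k-1}}x-S_{r_k}x-z_ka_k$ has $L_1$ norm $O(4^{-k})$. So it tends to $0$ a.u., by Chebyshev's inequality at level $2^{-k}$.

If $S_rx$ converged a.u., there would be a projection $e$ with $\tau(e)\geq1/2$ and $\|q_ke\|_\infty=\|z_ka_ke\|_\infty\to0$. But for every $k_0$ there are orthogonal projections $q_k'\leq q_k$, $k\geq k_0$, with sum $1$. Then
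$$\tau(e)=\sum_k\tau(q_k'eq_k')\leq\sup_{k\geq k_0}\|q_ke\|_\infty^2,$$
a contradiction. For the other limit take $r_k\to0$ and exchange the conditions on $j\leq k$ and $j>k$.
\end{proof}

It remains to prove Proposition \ref{pro:lower}. For $n\geq3$ we use Stein's radial example. In the plane we follow the idea of \cite{STW03}, with a version of the binary Besicovitch construction of \cite{Kei99} in which the pivots are unevenly spaced.

\begin{lemma}\label{lem:kakeya}
Let $\ell_1\geq\dots\geq\ell_N>0$ with $\ell_i\leq2^{-i}/10$. A fixed disc in $\R^2$ contains disjoint open sets $E_1,\dots,E_N$ with $|E_i|\lesssim\ell_i^2$, and a set $G$ with $|G|=3/2$, with the following property. Each point of $G$ is the centre of a circle of radius in $[1,3]$ that meets every $E_i$ in length at least $\ell_i$.
\end{lemma}

\begin{proof}
Put $b_i=\sum_{l\geq i}\ell_l$, with $b_i=0$ for $i>N$. For $s=\sum_l\epsilon_l2^{-l}\in(0,1)$ in binary, let $h(s)=\sum_l\epsilon_l2^{-l}b_l$. Since $(b_l)$ is nonincreasing, $h$ is a nondecreasing step function. Hence the map
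$$(s,d)\mapsto z=(-sd,\,d-h(s)),\qquad0<s<1,\quad1\leq d\leq2,$$
is injective. Its Jacobian has modulus $d$ off finitely many lines, so its image $G$ has measure $3/2$.

Take the circle with centre $z$ through $(0,-h(s))$. Its radius is $d\sqrt{1+s^2}$. Over $0\leq u\leq1/10$, its lower arc is the graph of
$$su-h(s)+O(u^2)=\sum_l\epsilon_l2^{-l}(u-b_l)+O(u^2).$$
Let $b_{i+1}<u<b_i$. For $l>i$ we have $0\leq u-b_l\leq(l-i)\ell_i$, so these terms add up to at most $2^{1-i}\ell_i$. Also $b_i\leq\ell_i^{1/2}\sum_{l\geq i}2^{-l/2}$, whence $u^2\lesssim2^{-i}\ell_i$. In the strip $b_{i+1}<u<b_i$, the arc thus lies at vertical distance less than $C2^{-i}\ell_i$ from one of the $2^i$ lines $u\mapsto\sum_{l\leq i}\epsilon_l2^{-l}(u-b_l)$. Let $E_i$ be the set of all points of the strip with this property. The strip has width $\ell_i$, so $|E_i|\leq2C\ell_i^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:lower}]
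Our functions $f$ will be lower semicontinuous. Then so is $r\mapsto\sigma_r*f(z)$, and it suffices to find real radii in $(1/2,\rho)$.

Let $n\geq3$, and let $\rho_0>1/2$ be the radius of the ball of volume $1$. Put
$$E_k=\{v:2^{-k-1}<|v/\rho_0|^n<2^{-k}\},\qquad f=\sum_{k=0}^N\phi(2^{-k})\one_{E_k}.$$
Then $\mu(f)\leq\phi$. For $z\in G=\{\rho_0\leq|z|\leq2\rho_0\}$, the sphere with centre $z$ through the origin meets $E_k$ in normalized measure $\gtrsim2^{-k(n-1)/n}$. As $I_n(\phi)\lesssim\sum_k2^{-k(n-1)/n}\phi(2^{-k})$, a large $N$ will do.

Let $n=2$. Put $a_k=2^{-k/2}\phi(2^{-k})$ and $D_m^2=\sum_{2^m\leq k<2^{m+1}}a_k^2$ for $m\geq0$. If $s\leq2^{1-2^m}$, then $(\int_0^s\phi^2)^{1/2}\leq\sum_{l\geq m}D_l$. Therefore
$$I_2(\phi)\lesssim\sum_m2^{m/2}\sum_{l\geq m}D_l\lesssim\sum_m2^{m/2}D_m.$$
Fix $m_0$ with $\sum_{m\leq m_0}2^{m/2}D_m\gtrsim A$. For $m\leq m_0$ and $2^m\leq k<2^{m+1}$ with $a_k>0$, cut $(2^{-k-1},2^{-k})$ into
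$$n_k=\lceil2^ma_k^2/D_m^2\rceil$$
equal intervals, and give each the value $\phi(2^{-k})$. List all these intervals by decreasing length as $J_1,J_2,\dots$, with values $c_1,c_2,\dots$. Then $\phi\geq c_i$ on $J_i$, and
$$\sum_ic_i|J_i|^{1/2}=2^{-1/2}\sum_ka_kn_k^{1/2}\geq2^{-1/2}\sum_{m\leq m_0}2^{m/2}D_m\gtrsim A.$$

Each $m$ contributes at most $2^{m+1}$ intervals, so at most $4K$ intervals come from indices $k\leq K$. It follows that $|J_i|\leq2^{-i/4}$. Keep a residue class of $i$ modulo $8$ that carries at least an eighth of the last sum, and relabel. Now $|J_i|^{1/2}\leq2^{1-i}$. Apply Lemma \ref{lem:kakeya} with $\ell_i=c'|J_i|^{1/2}$, where the constant $c'$ is so small that its hypothesis holds and $|E_i|\leq|J_i|$. The function $f=\sum_ic_i\one_{E_i}$ satisfies $\mu(f)\leq\phi$. Its mean over each circle of the lemma is $\gtrsim\sum_ic_i\ell_i\gtrsim A$.
\end{proof}

\section{Appendix}

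Here we prove the square function estimate used in Section 4. The scalar theorem is due to Guth, Wang and Zhang \cite{GWZ20}. The ingredients below come from their proof: the overlap of difference sets of planks, the reduction to a thin slice of the cone, and the C\'ordoba--Fefferman $L_4$ argument (see \cite{Fef73}). We arrange them as a recursion for the square function itself, which carries over to operators.

\begin{theorem}\label{thm:square}
Let $(\N,\tau,\R^3,\gamma)$ be a $W^*$-dynamical system and $0<\delta\leq1$. Let $\nu$ run over $M$ consecutive integers, where $M\delta\leq2\pi$. Suppose that $f_\nu\in L_4(\N)$ has spectrum in
$$\Gamma_\nu=\{(h\omega(\theta),\zeta):\ 1/4\leq h\leq4,\ |\theta-\nu\delta|\leq\delta,\ |\zeta-h|\leq\delta^2\}.$$
Then for every $\varepsilon>0$,
$$\Big\|\sum_\nu f_\nu\Big\|_4^4\leq C_\varepsilon M^\varepsilon\Big(\Big\|\sum_\nu|f_\nu|^2\Big\|_2^2+\Big\|\sum_\nu|f_\nu^*|^2\Big\|_2^2\Big).$$
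\end{theorem}

\begin{proof}
Fix a large integer $K$. Implicit constants will not depend on $K$. A smooth partition of unity in $h$ acts on every $f_\nu$ by the same averages of automorphisms, and so is bounded for the row and column norms. At the cost of a factor $C_K$, we may thus assume that $h$ stays in one interval of length $K^{-4}$.

Let $\mathcal B_k$ be the partition of $\mathbb Z$ into the blocks $[aK^k,(a+1)K^k)$, $a\in\mathbb Z$. We call $a$ the position of the block. Put $f_J=\sum_{\nu\in J}f_\nu$, with missing terms equal to zero, and
$$Q_k=\Big\|\sum_{J\in\mathcal B_k}|f_J|^2\Big\|_2^2+\Big\|\sum_{J\in\mathcal B_k}|f_J^*|^2\Big\|_2^2.$$
We claim that, with an absolute constant $C_0$,
\begin{equation}\label{rec}
Q_k\leq C_0Q_{k-1}\quad\text{whenever }k\geq1\text{ and }s:=K^k\delta\leq K^{-3}.
\end{equation}
This implies the theorem. Indeed, if $M<7K^3$ the triangle inequality suffices. Otherwise let $k$ be maximal with $7K^{k+3}\leq M$. Only $O(K^4)$ blocks of $\mathcal B_k$ occur, so
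$$\Big\|\sum_\nu f_\nu\Big\|_4^4\leq C_KQ_k\leq C_KM^{\log C_0/\log K}Q_0,$$
and we take $K$ large.

By symmetry under adjoints, it suffices for \eqref{rec} to bound the first term of $Q_k$. Expand $\sum_{J\in\mathcal B_k}|f_J|^2$ as the sum of $f_{J_1}^*f_{J_2}$ over pairs in $\mathcal B_{k-1}$ with a common parent. The pairs whose positions differ by at most $2$ contribute a self-adjoint operator lying between $\pm5\sum_{J\in\mathcal B_{k-1}}|f_J|^2$. Its squared $L_2$ norm is at most $25Q_{k-1}$. Write the sum of the remaining pairs as $\sum_{B\in\mathcal B_{k+1}}Y_B$, where $Y_B$ collects the pairs contained in $B$.

\medskip
\emph{The spectra of the $Y_B$ have bounded overlap.} A point $(\xi,\zeta)\in\operatorname{sp}Y_B$ has the form $(h_2\omega(\theta_2),\zeta_2)-(h_1\omega(\theta_1),\zeta_1)$, where $\theta_1$ is an angle belonging to $B$ and $s/K\leq|\theta_2-\theta_1|\leq2s$. The function $q(\theta)=\zeta-\xi\cdot\omega(\theta)$ then satisfies
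$$|q(\theta_1)|\lesssim s^2,\qquad|q'(\theta_1)|=h_2|\sin(\theta_2-\theta_1)|\geq s/(8K).$$
Each of the two sets $\{\pm q'\geq s/(8K)\}$ is an arc. On it, the condition $|q|\lesssim s^2$ defines a subarc of length $O(Ks)$. So $(\xi,\zeta)$ confines $\theta_1$ to two arcs of length $O(Ks)$, which leaves $O(1)$ choices of $B$. By the spectral theorem,
\begin{equation}\label{overlap}
\Big\|\sum_BY_B\Big\|_2^2\lesssim\sum_B\|Y_B\|_2^2\leq\sum_B\sum_{J_1,\dots,J_4\subset B}|\tau(f_{J_1}^*f_{J_2}f_{J_3}^*f_{J_4})|,
\end{equation}
where the $J_i$ run over $\mathcal B_{k-1}$.

\medskip
\emph{Only paired blocks contribute.} A nonzero term requires points $\Xi_i=(h_i\omega(\theta_i),\zeta_i)\in\operatorname{sp}f_{J_i}$ with $\Xi_1+\Xi_3=\Xi_2+\Xi_4$. With $d_i=\theta_i-\theta_1$, this gives
\begin{align*}
h_3\sin d_3&=h_2\sin d_2+h_4\sin d_4,\\
h_3(1-\cos d_3)&=h_2(1-\cos d_2)+h_4(1-\cos d_4)+O(\delta^2).
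\end{align*}
Here $|d_i|\leq2Ks\leq2K^{-2}$, $h_i/h_1=1+O(K^{-4})$ and $\delta\leq s/K$. Hence
$$d_3=d_2+d_4+O(K^{-3}s),\qquad d_3^2=d_2^2+d_4^2+O(K^{-2}s^2).$$
Squaring the first relation and subtracting the second gives $|d_2d_4|\lesssim(s/K)^2$. Write $J\sim J'$ when the positions differ by $O(1)$. We conclude that either $J_1\sim J_2$ and $J_3\sim J_4$, or $J_1\sim J_4$ and $J_2\sim J_3$.

In the first case, cyclicity of the trace bounds the term by
$$\|f_{J_2}f_{J_3}^*\|_2\|f_{J_4}f_{J_1}^*\|_2\leq\tau(|f_{J_2}|^2|f_{J_3}|^2)+\tau(|f_{J_4}|^2|f_{J_1}|^2).$$
In the second case it is bounded by
$$\|f_{J_1}^*f_{J_2}\|_2\|f_{J_3}^*f_{J_4}\|_2\leq\tau(|f_{J_1}^*|^2|f_{J_2}^*|^2)+\tau(|f_{J_3}^*|^2|f_{J_4}^*|^2).$$
Each pair of blocks appears $O(1)$ times, and all these traces are nonnegative. So \eqref{overlap} is $\lesssim Q_{k-1}$, which proves \eqref{rec}.
\end{proof}

\end{document}
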